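\documentclass[12pt]{article}
\usepackage{a4,amssymb,amsmath,theorem}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\qed}{\hfill$\square$\medskip}
\theoremstyle{change}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{beme}[satz]{Remarks}

\begin{document}
\title{Localization at high energies on a planar quantum graph
with random edge lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that the Kirchhoff Laplacian on a square lattice with
random edge lengths is spectrally and dynamically localized at all
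sufficiently high energies. The lengths may fluctuate arbitrarily
little, a bounded potential on the edges is allowed, and the decay rate
is an absolute constant. The proof is an induction on scales for the
conductance of the associated scattering network.
\end{abstract}

\section{Introduction}

The scaling theory of \cite{AALR} predicts that two-dimensional waves
with time reversal symmetry and without spin are localized by any amount
of disorder, far inside the spectrum as well as at its edges. Multiscale
analysis \cite{FS} and the fractional moment method \cite{AM} do not
decide this, since they need an initial estimate which usually comes
from strong disorder or from Lifshitz tails. A recent preprint
\cite{OAI} obtains pure point spectrum at every disorder for the
Anderson model on $\IZ^2$ with uniformly distributed potential. It does
not assert exponential decay of eigenfunctions or dynamical
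localization, and it works with random parameters of rank one.

For quantum graphs over $\IZ^d$, $d\ge2$, the theory began with Exner,
Helm and Stollmann \cite{EHS}, who proved localization at the bottom of
the spectrum for a random potential on the edges. Other geometries and
several particles are treated in \cite{Sch,Sab}. Klopp and Pankrashkin
dealt with random vertex couplings at strong disorder and near band
edges \cite{KP1}, and with random lengths near spectral edges when the
coupling constant is not zero \cite{KP2}. The simplest model of all is
the Laplacian with Kirchhoff conditions and random lengths, see also
\cite{LPPV}. To our knowledge it has not been shown to be localized at
any energy. In this paper we prove that in two dimensions it is
localized on a whole half-line.

Let $\Gamma$ be the metric graph with vertex set $\IZ^2$ in which the
nearest neighbour edge $e$ has length $l_e$. The $l_e$ are independent,
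with a common density $\varrho$ whose support is a compact subset of
$(0,\infty)$ and whose total variation $\Var\varrho$ on $\IR$ is finite.
Let $(q_e)$ be any bounded family of real numbers. The operator $H$ in
$L_2(\Gamma)=\bigoplus_eL_2(0,l_e)$ is defined by the form
\[
 \mathfrak h(f)=\sum_e\int_0^{l_e}\big(|f_e'|^2+q_e|f_e|^2\big),
\]
on the functions in $\bigoplus_eW_2^1(0,l_e)$ that are continuous at the
vertices. It acts as $-f_e''+q_ef_e$ with Kirchhoff conditions.

We group the vertices into the plaquettes $2v+\{0,1\}^2$, $v\in\IZ^2$,
which we call \emph{nodes}. A node has four inner edges and eight
\emph{legs}, two to each neighbouring node. We write $\chi_v$ for the
characteristic function of these twelve edges. Distances between nodes
are taken in the maximum norm, $B_r(v)$ is the closed ball, and
$B_r=B_r(0)$.

\section{The main results and the idea of their proof}

There are absolute constants $C_*,\gamma>0$ for which the following two
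theorems hold with
\[
 E_*=C_*\big((\Var\varrho)^2+\sup\nolimits_e|q_e|\big).
\]

\begin{satz}[Spectral localization]\label{main1}
Almost surely the spectrum of $H$ in $(E_*,\infty)$ is pure point, and
the corresponding subspace has an orthonormal basis of eigenfunctions
$u$ with $\|\chi_vu\|\le C_ue^{-\gamma|v|}$.
\end{satz}

\begin{satz}[Strong dynamical localization]\label{main2}
For every bounded open interval $I\subset(E_*,\infty)$ there is a
constant $C_I$ such that
\[
 \IE\,\sup_{|\varphi|\le1}\|\chi_v\,\varphi(H)P_I(H)\,\chi_w\|
 \le C_I\,e^{-2\gamma|v-w|}\qquad(v,w\in\IZ^2),
\]
the supremum being over Borel functions.
\end{satz}

We now sketch the argument. At high energy the phase gained along an
edge is almost uniformly distributed, so the problem reduces to one
scattering network without parameters. We replace some of its nodes by
absorbers, called open nodes. The transmission probabilities between
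them form an electrical network, and we follow its Dirichlet energy
while the true nodes are put back. If a \emph{single} channel is closed
by a uniformly distributed phase, the mean energy cannot increase. This
energy and its monotonicity are taken from \cite{OAI}. So is the general
plan of using increasingly rare resonant cells as absorbers and of
passing from small energy to a contraction for fractional moments. No
result of \cite{OAI} is used as an input.

An edge length is a parameter of rank two, and the monotonicity fails
for it. Three further ingredients deal with this. First, a plaquette
with phases $(1,1,1,-1)$ reflects every wave back into its own leg. Such
an \emph{ideal} node is a set of eight single channels. By a level
repulsion bound in the spirit of \cite{Min}, nearly ideal nodes almost
preserve the monotonicity, and they transmit hardly more than ideal ones
(Section \ref{sres}).

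Second, closing the open nodes ideally increases the decay length by at
most a constant factor (Section \ref{sideal}). In two dimensions the
energy of an affine function is bounded on all scales, so on some scale
it hardly drops. This way of selecting a scale is familiar from
homogenization \cite{AS}. We reduce to boundedly many channels and show
algebraically that an energy which does not drop must be small.

Third, the constant factor does not depend on how much we thin out the
open nodes in one step. Hence after finitely many steps the distance
between open nodes exceeds the decay length, and they can be dispensed
with (Section \ref{sind}).

\begin{beme}{\rm
(a) For $q=0$ the spectrum is almost surely $[0,\infty)$. If moreover the
lengths are uniform on $[1,1+\delta]$, then $E_*=4C_*\delta^{-2}$, while
$\gamma$ does not depend on $\delta$. The Dirichlet eigenvalues of the
edges need not be excluded.\\
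(b) By conditioning, $q$ may be the random potential of \cite{EHS},
independent of the lengths.\\
(c) We prove nothing below $E_*$, and nothing when all lengths are equal
and only the potential is random. We do not compute $C_*$ and $\gamma$.}
\end{beme}

\section{The proofs}

Constants $C,c>0$ are absolute unless indicated otherwise, and may change
from line to line.

\subsection{The scattering network}

We use the scattering description of \cite{KS}. For $E>\sup q_e$ put
$k_e=\sqrt{E-q_e}$ and write a solution on $e$ as
$k_e^{-1/2}(ae^{ik_es}+be^{-ik_es})$. Crossing $e$ multiplies an
amplitude by $z_e=e^{ik_el_e}$. A vertex maps incoming to outgoing
amplitudes by $2\kappa\kappa^\top/|\kappa|^2-1$, where $\kappa$ has the
four components $\sqrt{k_e}$. In the \emph{standard network} every
$\kappa$ is $(1,1,1,1)$ and the $z_e$ are independent and uniform on the
circle. We work with this network until Section \ref{scorr}.

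Write the phase of each leg as a product of two independent uniform
phases, one for each end. Then the nodes scatter by independent
symmetric unitary $8\times8$ matrices
\[
 U=Z\sigma Z .
\]
Here $\sigma$ depends on the four inner edges and $Z$ is diagonal with
independent uniform phases. Let $\cL$ be the law of $U$. A node with
$U=-Z^2$ is called \emph{ideal}.

A \emph{state} consists of finitely many \emph{closed} nodes, each
carrying a symmetric unitary matrix. The other nodes are \emph{open} and
absorb whatever arrives. The leg ends at open nodes are the
\emph{channels}, and $S_{xy}$ is the amplitude arriving in $x$ when a
unit amplitude is emitted from $y$. If all nodes are open, $S$ exchanges
the two ends of each leg. Closing an open node $v$ with the matrix $U$
gives
\begin{equation}\label{close}
 S'_{xy}=S_{xy}+g_x^\top U(1-RU)^{-1}g_y,\qquad R=S_{vv},\quad g_x=S_{vx},
\end{equation}
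for $x,y\notin v$. The same formula closes several nodes at once, the
order of closing is immaterial, and $S$ stays symmetric and unitary. In
particular $\sum_{x\notin v}g_xg_x^*=1-RR^*$. All our random matrices are
\emph{isotropic}: $\zeta U$ has the law of $U$ whenever $|\zeta|=1$. The
inverse in (\ref{close}) then exists almost surely.

Put $P_{xy}=|S_{xy}|^2$. For disjoint sets of nodes let $T(X,Y)$ be the
sum of $P_{xy}$ over the channels $x$ in $X$ and $y$ in $Y$. We write
$T^\circ(X,Y)$ for this sum after all nodes of $X\cup Y$ have been
opened. A function $f$ of the nodes is regarded as a function of the
channels, and
\[
 \cE(f)=\tfrac12\sum_{x,y}P_{xy}|f_x-f_y|^2,\qquad
 \cE_4(f)=\tfrac12\sum_{x,y}P_{xy}|f_x-f_y|^4 .
\]
Further $\cG_x=\sum_yP_{xy}|f_x-f_y|^2$ and $\cG_v=\sum_{x\in v}\cG_x$,
so that $\sum_v\cG_v=2\cE$. If the boundary nodes of a square $Q$ are
open, the channels inside $Q$ and those pointing from the boundary into
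its interior form an invariant block of $S$. All that follows applies to
this block, whose energy is denoted by $\cE_Q$.

\begin{lemma}\label{basic}
Close $v$ with an isotropic $U$ and put
$\Pi_{xy}=\sum_{n\ge0}|g_x^\top U(RU)^ng_y|^2$. Then $\Pi$ is symmetric,
$\sum_y\Pi_{xy}=\|g_x\|^2$ and $\IE P'=P+\IE\Pi$. Moreover:
\begin{itemize}
\item[(a)] If $v\notin X\cup Y$, then $\IE\,T'(X,Y)^p\ge T(X,Y)^p$ for
all $p>0$.
\item[(b)] If $v\in X\cup Y$, then $\IE\,T'(X,Y)\le T(X,Y)$.
\item[(c)] For real $f$ and $a=f-f_v$ we have
$\IE\cE'-\cE=-\IE\langle a,\Pi a\rangle$ with
$|\langle a,\Pi a\rangle|\le\cG_v$, and
$\IE\cE_4'-\cE_4\le8\sum_x\|g_x\|^2a_x^4$.
\end{itemize}
\end{lemma}
\pf Replace $U$ by $\zeta U$. Then $S'$ is bounded and holomorphic in
$|\zeta|<1$, with value $S$ at $\zeta=0$. Parseval's identity gives the
mean of $P'$, and unitarity gives the row sums of $\Pi$. Part (a) is the
subharmonicity of $\|S'_{XY}\|_\HS^{2p}$. Parts (b) and (c) follow from
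the row sums, together with $|a_x-a_y|^4\le8(a_x^4+a_y^4)$. \qed

Thus, in an upper bound for $\IE\,T(X,Y)^p$ with $p\le1$, we may enlarge
and open $X$ and $Y$, and we may close any other node.

\subsection{Single channels}\label{ssingle}

An ideal node closes its eight channels by independent uniform phases.
Here we study such closings for an arbitrary finite symmetric unitary
matrix $S$. Let $h$ be a real function of the channels, also viewed as a
diagonal matrix, and put $A=ShS^*-h$. Then
\[
 A_{xx}=\sum_yP_{xy}(h_y-h_x),\qquad \sum_y|A_{xy}|^2=\cG_x,\qquad
 AS=[S,h].
\]

A channel can also be closed partially. For diagonal $r$ with $\|r\|<1$
put $d=(1-|r|^2)^{1/2}$ and $S_r=d(1-Sr)^{-1}(S-\bar r)d^{-1}$. This is
the symmetric unitary matrix obtained by placing a barrier with
reflection coefficient $r_j$ in each channel $j$. The identity
$(S-\bar r)d^{-2}h(S^*-r)-(1-Sr)d^{-2}h(1-\bar rS^*)=A$ shows that
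\begin{equation}\label{congr}
 A_r=d(1-Sr)^{-1}A\,(1-\bar rS^*)^{-1}d .
\end{equation}
Suppose that $r$ has a single entry, at $j$, and let $a=S_{jj}$. For
$x,y\ne j$,
\[
 (S_r)_{xy}=S_{xy}+\tau S_{xj}S_{jy},\qquad
 \tau=\frac r{1-ar},\qquad
 |(S_r)_{xj}|^2=\frac{1-|r|^2}{|1-ar|^2}\,P_{xj}.
\]
For $|r|=1$ these formulas close $j$. Closing $S_r$ with a phase $u$ is
the same as closing $S$ with $(r+u)/(1+\bar ru)$. For uniform $u$ the
latter has the harmonic measure $\omega_r$ as its law.

A \emph{splitting} at $j$ is the passage to $S_r$ with a random $r$,
$|r|\le1$, such that $\IE\,\omega_r=\omega_0$; here $\omega_r=\delta_r$
for $|r|=1$. Examples are a uniform phase, or $r$ uniform in a centred
disc. A splitting does not change the law of the matrix obtained when $j$
is finally closed. Let $\lambda=1-|a|^2$. If $\lambda=0$, the channel is
decoupled and nothing happens. Otherwise $\IE\tau=0$, and with
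$\vartheta=\lambda\,\IE|\tau|^2$ and unitarity we get
\begin{equation}\label{schur}
 \IE P'_{xy}=P_{xy}+\vartheta\lambda^{-1}P_{xj}P_{jy},\qquad
 \IE P'_{xj}=(1-\vartheta)P_{xj}.
\end{equation}
Let $\xi$ take the value $h_x-h_j$ with probability $P_{xj}/\lambda$,
$x\neq j$, and let $m_p$ be its $p$-th moment. By (\ref{schur}),
\begin{equation}\label{drift}
 \IE\cE'-\cE=-\vartheta\lambda m_1^2,\qquad
 \IE\cE_4'-\cE_4=\vartheta\lambda\,(3m_2^2-4m_1m_3).
\end{equation}
So splittings decrease every energy in the mean. A full closing has
$\vartheta=1$ and decreases $\cE$ by $A_{jj}^2/\lambda\ge A_{jj}^2$.

Fix a set $J$ of channels and assume $\max h-\min h\le1$. Let $\bar\cE$
be the mean of $\cE(h)$ after all of $J$ has been closed, and call
$D=\cE-\bar\cE$ the \emph{deficit}. Under splittings in $J$, $\bar\cE$ is
a martingale and $D$ is a supermartingale. Moreover $D\ge A_{xx}^2$ for
every $x\in J$.

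\begin{lemma}[Rigidity]\label{rigid}
If $J$ has at most $n$ channels, then
\[
 \cE(h)\le2\sum_{y\notin J}\cG_y+Cn^3\sqrt D .
\]
\end{lemma}
\pf Let $x,y,j\in J$ be distinct, and let $r_y,r_j$ be independent and
uniform in the disc of radius $1/4$. Then $\IE(A_r)_{xx}^2\le D$. The
determinant $\Delta=\det(1-Sr)$ lies between two absolute constants in
modulus. By (\ref{congr}), $|\Delta|^2(A_r)_{xx}$ is a polynomial of
degree at most one in each of $r_y,\bar r_y,r_j,\bar r_j$. Hence its
coefficients are $O(\sqrt D)$. Keep the terms free of $\bar r$ and divide
by $\Delta$. It follows that the Taylor coefficients
\[
 A_{xx},\quad S_{xy}A_{yx},\quad S_{xj}A_{jx},\quad
 S_{xy}S_{yj}A_{jx}+S_{xj}S_{jy}A_{yx}
\]
of $[(1-Sr)^{-1}A]_{xx}$ are $O(\sqrt D)$. The bounds on the first two
need only the variable $r_y$. The product of the two summands in the last
coefficient is $O(D)$, so each of them is $O(\sqrt D)$. Consequently
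$|S_{xy}S_{yj}A_{jx}|\le C\sqrt D$ for all $x,y,j\in J$ with $x\neq y$.

Let $W^2=\sum_{x,y\in J}|[S,h]_{xy}|^2$. In one factor insert
$[S,h]_{xy}=\sum_jA_{xj}S_{jy}$, and in the other use
$|[S,h]_{xy}|\le|S_{xy}|$ for the terms with $j\in J$. For the terms with
$j\notin J$ use the Schwarz inequality. This gives
\[
 W^2\le Cn^3\sqrt D+W\Big(\sum_{j\notin J}\cG_j\Big)^{1/2}.
\]
Since $\cE\le\frac12W^2+\sum_{j\notin J}\cG_j$, the claim follows. \qed

To apply this lemma we must remove almost all channels of $J$ without
creating long jumps of $h$.

\begin{lemma}[Reduction]\label{reduce}
Let $n\ge1$ and $\Lambda>0$. There is an almost surely finite sequence of
splittings in $J$ whose outcome $S^\dagger$ has $\cE^\dagger>\Lambda$ or
has at most $n$ channels of $J$ left, and
\[
 \IE\,\cE_4^\dagger\le\cE_4+2D+40\Lambda^2/n .
\]
\end{lemma}
\pf As long as $\cE\le\Lambda$ and $n'>n$ channels are left, choose one
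of them, $j$, with $\cG_j\le2\Lambda/n'$. Choose $r_*$ with
$|r_*|=1/3$ and $ar_*\ge0$. The density of $\omega_{r_*}$ is at most $2$.
So we obtain a splitting by taking $r=r_*$ with probability $1/2$, and
otherwise a phase with law $2\omega_0-\omega_{r_*}$. For it,
\[
 \vartheta=1-\frac4{(3-|a|)^2}
 =(1-|a|)\,\frac{5-|a|}{(3-|a|)^2}\le\lambda .
\]
Since $|m_3|\le m_2$, we have $4|m_1m_3|\le2m_1^2+2m_2^2$. By
(\ref{drift}) the mean increment of $\cE_4+2\cE$ is therefore at most
$5\lambda^2m_2^2=5\cG_j^2\le20\Lambda^2/n'^2$. Each step closes a channel
with probability $1/2$, so on average at most two steps are made for each
value of $n'$. Sum over $n'>n$ and use $\IE\cE^\dagger\ge\bar\cE$. \qed

\subsection{Nearly ideal nodes}\label{sres}

Write the phases of the four inner edges as
$z_e=z_e^0(1+i\xi_e)/(1-i\xi_e)$ with $z^0=(1,1,1,-1)$. At $\xi=0$ a
solution changes sign when followed around the plaquette, so it vanishes
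at the four vertices. The Kirchhoff conditions then determine its
derivatives $c_1,\dots,c_4$ on the inner edges uniquely, because the
homogeneous system is $c_1=c_2=c_3=c_4=-c_1$. Hence $\sigma(\xi)$ is a
rational function, holomorphic near $0\in\mathbb C^4$, and
$\sigma(0)=-1$.

Fix a unit vector $\omega\in\IR^4$ and an open node $v$ in an arbitrary
state. Let $\Pi^\ep$ be the kernel of Lemma \ref{basic} for
$U_\ep=Z\sigma(\ep\omega)Z$.

\begin{satz}[Comparison with ideal nodes]\label{compare}
Uniformly in the state and in $\omega$, the following hold.
\begin{itemize}
\item[(a)] For real $f$, $a=f-f_v$ and $0<\ep\le1$,
\[
 \IE\langle a,\Pi^\ep a\rangle\ge-C\ep^c\,\cG_v .
\]
\item[(b)] Let $\log(1/\ep)$ be uniform on $[s/20,s/10]$, and let $X,Y$
be disjoint sets of nodes not containing $v$. Then, as $s\to\infty$,
\[
 \IE\langle1_X,\Pi^\ep1_Y\rangle\le\IE\langle1_X,\Pi^01_Y\rangle
 +o(1)\,T(v,X\cup Y).
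\]
\end{itemize}
\end{satz}
\pf Put $K_\ep=RU_\ep$ and $b_{xy}=\|g_x\|^2\|g_y\|^2$. Since
$\sum_x\|g_x\|^2\le8$, an error $O(b_{xy})$ in the kernel contributes
$O(\cG_v)$ in (a) and $O(T(v,X\cup Y))$ in (b). Let $N\ge2$, $q=1-1/N$,
and let $\delta>0$ be small.

\emph{Step 1: short paths.} Let
$F^\ep_{xy}=\sum_nq^n|g_x^\top U_\ep K_\ep^ng_y|^2$. Then
$0\le F^\ep\le\Pi^\ep$ entrywise, and
$|F^\ep_{xy}-F^0_{xy}|\le C\ep N^2b_{xy}$. The kernel $q\,\IE F^0$ is the
mean change of $P$ off $v$ under eight splittings with $r$ uniform on
$|r|=\sqrt q$. By (\ref{schur}) it is positive semidefinite.

\emph{Step 2: resonances are simple.} Call $Z$ regular if no closed disc
of radius $3\delta$ centred on the unit circle contains two eigenvalues
of $K_0=-RZ^2$, counted with multiplicity. For $|\zeta|=1$,
$\det(\zeta-K_0)$ is affine in each of the eight uniform phases in $Z^2$,
and its constant term has modulus one. For a uniform phase $u$ and $p<1$,
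\begin{equation}\label{affine}
 \IE|\alpha+\beta u|^{-p}\le C_p|\alpha|^{-p}.
\end{equation}
Hence $\IE|\det(\zeta-K_0)|^{-3/4}\le C$. If $Z$ is not regular, then
$|\det(\zeta-K_0)|\le C\delta^2$ at some point of a fixed $\delta$-net of
the circle. This has probability at most
$C\delta^{-1}\delta^{3/2}=C\delta^{1/2}$.

\emph{Step 3: long paths.} Let $Z$ be regular. Choose
$r\in[1-2\delta,1-\delta]$ at distance at least $\delta/20$ from the
moduli of the eight eigenvalues of $K_0$. The eigenvalues of modulus
greater than $r$ are simple and at distance at least $\delta$ from all
others. Consider the circles of radius $\delta/40$ about them and the
circle of radius $r$ about $0$. By Cramer's rule the resolvent of $K_0$
is $O(\delta^{-8})$ there, and so is that of $K_\ep$ for complex
$|\ep|\le\ep_1:=c\delta^8$. For these $\ep$ the outer eigenvalues $\mu$
and their projections $Q_\mu$ are holomorphic,
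$\|Q_\mu\|\le C\delta^{-8}$, and
\[
 K_\ep^n=\sum_\mu\mu^nQ_\mu+O\big(\delta^{-8}(1-\delta)^n\big).
\]
Now let $0\le\ep\le\ep_1/2$. The matrix $U_\ep Q_\mu$ is symmetric and of
rank one, so it equals $\phi\phi^\top$, where
$\phi^\top K_\ep=\mu\phi^\top$. Put
$p_\mu(x)=|g_x^\top\phi|^2=|g_x^\top U_\ep Q_\mu g_x|$. Then
\begin{equation}\label{width}
 \sum_xp_\mu(x)=\phi^\top(1-RR^*)\bar\phi=(1-|\mu|^2)\|Q_\mu\| .
\end{equation}
In particular eigenvalues on the unit circle do not contribute to
$\Pi^\ep$. Insert the expansion of $K_\ep^n$ into $\Pi^\ep-F^\ep$. For
$\mu\neq\mu'$ and $z=\mu\bar\mu'$ we have
$2|1-qz|\ge|1-z|\ge|\mu-\mu'|\ge\delta/2$, so
\[
 \sum_n(1-q^n)z^n=\frac{(1-q)z}{(1-z)(1-qz)}=O(\delta^{-2}N^{-1}).
\]
The terms containing the remainder are estimated by $1-q^n\le n/N$. We
obtain
\begin{equation}\label{tail}
 \Pi^\ep_{xy}=F^\ep_{xy}
 +\sum_\mu w(\mu)\,\frac{p_\mu(x)p_\mu(y)}{1-|\mu|^2}
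 +O(\delta^{-C}N^{-1})\,b_{xy},
\end{equation}
where $w(\mu)=(1-q)|\mu|^2/(1-q|\mu|^2)\in[0,1]$ and $0/0=0$.

\emph{Step 4: proof of (a).} The middle term of (\ref{tail}) is positive
semidefinite. For non-regular $Z$ both $|\langle a,\Pi^\ep a\rangle|$ and
$|\langle a,F^\ep a\rangle|$ are at most $\cG_v$. With Steps 1 and 2,
\[
 \IE\langle a,\Pi^\ep a\rangle\ge
 -C\big(\delta^{1/2}+\delta^{-C}N^{-1}+\ep N^2\big)\cG_v .
\]
Take $N=2\ep^{-1/3}$ and for $\delta$ a small power of $\ep$. If $\ep$ is
bounded away from $0$, use Lemma \ref{basic}(c) instead.

\emph{Step 5: widths rarely decrease.} Fix a regular $Z$ and an outer
eigenvalue. The function
$\beta(\ep)=1-\mu(\ep)\overline{\mu(\bar\ep)}$ is holomorphic for
$|\ep|<\ep_1$ and equals $1-|\mu|^2$ for real $\ep$. We claim that, for
$0<\eta<1/2$,
\begin{equation}\label{good}
 \beta(\ep)\ge(1-\eta)\beta(0)
\end{equation}
for all $\ep\in(0,\ep_1)$ outside a set of measure $C\eta^{-2}$ with
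respect to $d\ep/\ep$.

We may assume that $\beta(0)>0$ and that $\beta$ is not constant. The
number $1-\beta(\ep)$ is an eigenvalue of
$K_\ep\otimes\overline{K_{\bar\ep}}$, whose entries are rational in $\ep$
of bounded degree. So $\beta$ takes every value, with finitely many
exceptions, at most $C$ times. The spherical area covered by
$\beta/\beta(0)$, counted with multiplicity, is thus at most $C$. Let
$\Theta(t)$ be the spherical length of the image of $|\ep|=t$. The
Schwarz inequality gives $\int_0^{\ep_1}\Theta(t)^2dt/t\le C$. By the
maximum principle each circle contains a point with
$|\beta/\beta(0)|\ge1$. If $\Theta(t)\le c\eta$, then
$|\beta/\beta(0)|\ge1-\eta$ on the whole circle. This proves the claim.

\emph{Step 6: proof of (b).} Let $G=T(v,X\cup Y)$ and
$p^\ep(X)=\sum_{x\in X}p_{\mu(\ep)}(x)$. By (\ref{width}) and Cauchy's
estimate,
\[
 p^\ep(X)\le C\delta^{-8}\min\{\beta(\ep),G\},\qquad
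 |p^\ep(X)-p^0(X)|\le C\delta^{-16}\ep\,G,
\]
and likewise for $Y$. If (\ref{good}) holds, we replace first
$p^\ep(X)$, then $p^\ep(Y)$ and $\beta(\ep)$ by their values at $0$, and
find
\[
 \frac{p^\ep(X)p^\ep(Y)}{\beta(\ep)}\le
 \frac{p^0(X)p^0(Y)}{\beta(0)}+C\delta^{-C}(\eta+\ep)G .
\]
Also $w$ is Lipschitz with constant $CN$. If $Z$ is not regular, or if
(\ref{good}) fails for some outer eigenvalue, we use
$\langle1_X,\Pi^\ep1_Y\rangle\le G$. For large $s$, (\ref{tail}) now
bounds the error in (b) by
\[
 C\big(\delta^{1/2}+\delta^{-C}(N^{-1}+\eta+N^2e^{-s/20})
 +\eta^{-2}s^{-1}\big)G .
\]
Choose $\delta$, then $N$ and $\eta$, and let $s\to\infty$. \qed

\subsection{The a priori estimate}

We close the nodes in random order, leaving the nearly ideal ones to the
end. For $s\ge s_0$ let $\cL_s$ be the law of $Z\sigma(\ep\omega)Z$, with
$\omega$ uniform on the sphere and $\ep$ as in Theorem \ref{compare}(b).
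Under $\int_{s_0}^\infty e^{-s}\cL_s\,ds$ the vector $\xi=\ep\omega$ lies
in the unit ball and has a density bounded by
\[
 C|\xi|^{-4}\min\{|\xi|^{10},e^{-s_0}\}\le Ce^{-3s_0/5}.
\]
Under $\cL$ its density is bounded below on that ball. For a large
absolute constant $s_0$ we can therefore write
$\cL=\int_0^\infty e^{-s}\cL_s\,ds$, where for $s<s_0$ the isotropic law
$\cL_s$ is the normalized remainder.

Give each node an independent exponential time $s$, at which it is closed
with law $\cL_s$. Let $\cL^t$ be the law of a node at time $t$. It is
open with probability $e^{-t}$, and $\cL^\infty=\cL$. Let $\cI^t$ be the
law obtained from $\cL^t$ by closing the node ideally if it is still
open.

Start from any state and let time run for a finite set $\Sigma$ of its
open nodes. By Lemma \ref{basic}(c) and Theorem \ref{compare}(a), applied
to real and imaginary parts,
\begin{equation}\label{gron}
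 \frac d{ds}\,\IE\cE(f)\le Ce^{-cs}\,\IE\sum_{v\in\Sigma}\cG_v
 \le2Ce^{-cs}\,\IE\cE(f).
\end{equation}
Here only open nodes contribute to the sum, and each node may be stopped
at a time of its own. Thus running time multiplies the mean energy by at
most a constant. Ideal closings and splittings decrease it. This proves
the following.

\begin{satz}[A priori estimate]\label{apriori}
Let finitely many nodes be independent with laws $\cL^{t_v}$ or
$\cI^{t_v}$, $0\le t_v\le\infty$, and let the others be open. Then
\[
 \IE\,\cE(f)\le C\sum_{v\sim w}|f_v-f_w|^2,
\]
also after further splittings. For $\cE_Q$ the sum runs over $Q$.
\end{satz}

If $f=0$ on $X$ and $f=1$ on $Y$, then $T(X,Y)\le\cE(f)$. Since the
dimension is two, a radial $f$ gives
\begin{equation}\label{annulus}
 \IE\,T^\circ(B_r,B_R^c)\le C\qquad(R\ge 6r/5).
\end{equation}

\subsection{Barriers in series}

The next statement takes the place of the geometric resolvent inequality.
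It is a finite volume criterion in the sense of \cite{ASFH}, with
constants that do not depend on the scale. We need a form of the weak
$L_1$ bound of \cite[Lemma 3.1]{AENSS}: for a contraction $K$ and a
uniform phase $\zeta$,
\begin{equation}\label{weak}
 \IE\,\|a(1-\zeta K)^{-1}b\|_\HS^{1/2}\le
 C\,\|a\|_\HS^{1/2}\|b\|_\HS^{1/2}.
\end{equation}
Indeed, for a unit vector $u$ the function
$\langle u,(1-\zeta K)^{-1}u\rangle$ has positive real part in the disc
and equals $1$ at $0$. The mean of the square root of its modulus is thus
at most $\sqrt2$. Polarization gives (\ref{weak}) when $a$ is a row and
$b$ a column. The general case follows by testing with independent
standard Gaussian vectors $g,g'$, because
$\IE|\langle g,Fg'\rangle|^{1/2}\ge c\|F\|_\HS^{1/2}$ for every matrix
$F$.

\begin{satz}[Series estimate]\label{series}
There is an absolute constant $\ep_0>0$ with the following property. Let
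the nodes be independent, each being open or closed with an isotropic
matrix, and suppose that
\[
 \IE\,T^\circ(B_L(v),B_{3L}(v)^c)^{1/4}\le2\ep_0\quad\text{for all }v .
\]
If $X\subset B_L(v)$, $Y\cap B_R(v)=\emptyset$ and $R>3L$, then
\[
 \IE\,T^\circ(X,Y)^{1/4}\le Ce^{-cR/L},
\]
also after any other set of nodes has been opened.
\end{satz}
\pf Let $\tau(R)$ be the supremum of the left side over $v,X,Y$ and the
opened set. Open the ring $W=\{w:|w-v|=3L+1\}$, and in the resulting
state put $\alpha^2=T(X,W)$ and $\beta^2=T(W,Y)$. The ring separates $X$
from $Y$, so $S_{XY}=0$, and $\alpha,\beta$ are independent. By Lemma
\ref{basic}(a),(b) we have $\IE\alpha^{1/2}\le2\ep_0$. Now restore the
nodes of $W$. By Lemma \ref{basic}(b) the conditional mean of $T(X,Y)$ is
at most $\alpha^2$, so $\tau(R)\le2\ep_0$. By isotropy, (\ref{close}) and
(\ref{weak}), the conditional mean of $T(X,Y)^{1/4}$ is at most
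$C_1(\alpha\beta)^{1/2}$. Twelve balls of radius $L$ centred on $W$ cover
$W$. For $R\ge6L+2$ we conclude
\begin{equation}\label{iter}
 \tau(R)\le24\,C_1\ep_0\,\tau(R-3L-1).
\end{equation}
We fix $\ep_0$ so that $24\,C_1\ep_0\le1/4$ and iterate. \qed

Call a node law \emph{screened at scale $L$} if
$\IE\,T^\circ(B_L,B_{3L}^c)^{1/4}\le\ep_0$ for independent nodes with
this law.

\begin{lemma}\label{flux}
Suppose that $\cL^t$ or $\cI^t$ is screened at scale $L$. Let $X$ be a
set of diameter at most $L'$, where $L'\ge L$, let $b\ge8L$, and let
$Y=\{w:\dist(w,X)>b\}$. Assume that the nodes outside $X\cup Y$ have the
screened law, possibly with some of them opened. The remaining nodes may
have any isotropic laws. Then
\[
 \IE\,T(X,Y)\le C(L'/L)^2e^{-cb/L}.
\]
\end{lemma}
\pf Open $X$ and cover it by $C(L'/L)^2$ balls of radius $L$ centred in
$X$. By Lemma \ref{basic} it suffices to bound
$\IE\,T^\circ(B_L,B_b^c)$ for the screened law. With
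$b'=\lfloor b/2\rfloor$ put $\alpha^2=T^\circ(B_L,B_{b'}^c)$ and
$\beta^2=T^\circ(B_{b'+1},B_b^c)$. These are independent and have bounded
means by (\ref{annulus}). Open the ring $|w|=b'+1$ and restore it. Lemma
\ref{basic}(b), applied on either side, gives
\[
 \IE\,T^\circ(B_L,B_b^c)\le\IE\min\{\alpha^2,\beta^2\}
 \le\IE\alpha\;\IE\beta .
\]
Finally
$\IE\alpha\le(\IE\alpha^{1/2})^{2/3}(\IE\alpha^2)^{1/3}\le Ce^{-cb/L}$ by
Theorem \ref{series}. \qed

\subsection{Localization for ideal closings}\label{sideal}

The point of the following theorem is that its constant depends neither
on the density of the open nodes nor on the scale.

\begin{satz}\label{ideal}
There is an absolute constant $K$ such that, if $\cL^t$ is screened at
scale $\ell$, then $\cI^t$ is screened at some scale $L\le K\ell$.
\end{satz}
\pf We use a small $\theta>0$, integers $n,m$, a small $\delta>0$ and
integers $j_0,K_0,K_1$. They will be chosen in this order, independently
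of $t$ and $\ell$. Put $b=K_1\ell$ and $L_j=m^jK_0b$ for $0\le j\le j_0$.

A square $Q$ of side $L$ is \emph{prepared} if its boundary nodes are
open, its interior nodes within distance $b$ of the boundary have law
$\cL^t$, and the others have law $\cI^t$. For $i=1,2$ let $\nu_i(L)$ be
the mean of $\cE_Q(v_i/L)$ in a prepared square. By Theorem
\ref{apriori}, $\nu_i\le M$ for an absolute constant $M$. Fix $j<j_0$ and
write $L=L_j$, $L'=mL$. Let $Q'$ be a square of side $L'$ and
$h(v)=v_i/L'$. In Steps 1--3 all energies refer to the block of $Q'$.

\emph{Step 1: short jumps.} Let $\Sigma\subset Q'$ and
$1/L'\le\rho\le1$, and let $N_\Sigma$ be the number of nodes of $Q'$
within distance $\rho L'$ of $\Sigma$. In all the random states covered
by Theorem \ref{apriori},
\begin{equation}\label{short}
 \IE\sum_{x\in\Sigma}\ \sum_{y:\,|h_x-h_y|\le\rho}P_{xy}(h_x-h_y)^2
 \le CN_\Sigma/L'^2 .
\end{equation}
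To see this, apply that theorem to
$f=\rho\,e^{ih/\rho}\big(1-\dist(\cdot,\Sigma)/\rho L'\big)_+$. This
function has Lipschitz constant $2/L'$. For the pairs in (\ref{short}) it
satisfies
$|f_x-f_y|\ge\rho|\sin((h_x-h_y)/\rho)|\ge\frac12|h_x-h_y|$.

\emph{Step 2: gluing.} Divide $Q'$ into $m^2$ prepared squares of side
$L$, and let $\Sigma$ be the set of nodes on the dividing lines in the
interior of $Q'$. While $\Sigma$ is open the small squares are decoupled,
and $\IE\cE(h)\le\nu_i(L)+C/L$. Now let time run on $\Sigma$ from $0$ to
$t$. At each moment we bound $\IE\sum_{v\in\Sigma}\cG_v$ as follows.
Jumps with $|h_x-h_y|\le2b/L'$ contribute at most $Cb/L$, by
(\ref{short}). For the other jumps, cut $\Sigma$ into $C(L'/\ell)^2$
pieces of diameter at most $\ell$ and apply Lemma \ref{flux} to each
piece. Both contributions, and the term $C/L$, are small multiples of
\[
 \eta:=C/K_0+C(m^{j_0}K_0K_1)^2e^{-cK_1}
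\]
if $C$ is large enough here. Let $S^1$ be the state at time $t$. By
(\ref{gron}),
\[
 \IE\,\cE^1(h)\le\nu_i(L)+\eta .
\]
Next apply Lemma \ref{flux} in $S^1$ with $X$ equal to a small square,
boundary included. It shows that the jumps longer than $2L$ have total
mean weight at most $\eta$. Hence
\[
 \IE\,\cE_4^1(h)\le4M/m^2+\eta .
\]
Let $J$ consist of the channels of $S^1$ at distance greater than $b$
from the boundary of $Q'$. Closing $J$ ideally makes $Q'$ a prepared
square. The corresponding deficit therefore satisfies
\begin{equation}\label{deficit}
 0\le\IE D\le\nu_i(L)-\nu_i(L')+\eta .
\end{equation}

\emph{Step 3: a scale with small deficit.} Take $j_0\ge2M/\delta$, and
then $K_0$ and $K_1$ so large that $\eta\le\delta$ and $K_0\ge1/\theta$.
For some $j<j_0$ the sum $\nu_1+\nu_2$ drops by at most $\delta$ from
$L_j$ to $L_{j+1}$. By (\ref{deficit}) neither $\nu_i$ rises by more than
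$\eta$. So for this $j$ and both $i$ we have $\IE D\le3\delta$.

Apply Lemma \ref{reduce} to $S^1$ with $\Lambda=M/\theta$. The event
$\cE^\dagger>\Lambda$ has probability at most $\theta$. The channels
outside $J$ lie within distance $b\le\theta L'$ of the boundary of $Q'$.
For their jumps with $|h_x-h_y|\le\theta$ we use (\ref{short}), and for
the others we use $\cE_4^\dagger$. This gives
\[
 \IE\sum_{y\notin J}\cG_y^\dagger\le C\theta+
 \frac2{\theta^2}\Big(\frac{4M}{m^2}+7\delta+\frac{40M^2}{\theta^2n}\Big).
\]
On the event $\cE^\dagger\le\Lambda$ Lemma \ref{rigid} applies, and
$\IE\sqrt{D^\dagger}\le\sqrt{3\delta}$. Closing what is left of $J$ does
not increase the conditional mean of the energy. We choose $n,m$ large
and then $\delta$ small, and obtain for the prepared square
\begin{equation}\label{small}
 \IE\min\{1,\cE_{Q'}(v_i/L')\}\le C\theta\qquad(i=1,2).
\end{equation}

\emph{Step 4: the annulus.} Let $f=\min\{1,(|v|/L'-1)_+\}$. Cover the
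region $L'\le|v|\le2L'$ by twelve prepared squares of side $L'$, and let
all other nodes be open. Since $f$ has Lipschitz constant $1/L'$,
\[
 \cE(f)\le\sum_Q\big(\cE_Q(v_1/L')+\cE_Q(v_2/L')\big)+C/L' .
\]
Condition on this state. Let time run up to $t$ on the lines between the
squares, and then close all open nodes with $L'<|v|<2L'$ ideally. By
(\ref{gron}) the mean of $\cE(f)$ grows by at most a constant factor. All
nodes with $L'<|v|<2L'$ now have law $\cI^t$. With (\ref{small}) and
Lemma \ref{basic}(b) we see that $T=T^\circ(B_{L'},B_{3L'}^c)$ satisfies
$\IE\min\{1,T\}\le C\theta$ under $\cI^t$. Since $\IE T\le C$ by
(\ref{annulus}), H\"older's inequality gives
$\IE T^{1/4}\le C\theta^{1/4}$. This is at most $\ep_0$ for a suitable
absolute $\theta$. \qed

\subsection{The initial length scale and the induction step}\label{sind}

Any positive density of open nodes provides an initial scale. Indeed, let
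$f$ be a radial function with Lipschitz constant $1/L$ which is $0$ on
$B_L$ and $1$ off $B_{2L}$. Lemma \ref{basic}(c) gives
$\frac d{ds}\IE\cE_4(f)\le16\,\IE\cE_4(f)$. Hence under $\cL^t$,
\[
 \IE\,T^\circ(B_L,B_{3L}^c)\le\IE\cE_4(f)\le Ce^{16t}L^{-2}.
\]
So for every finite $t$ the law $\cL^t$ is screened at some scale.

\begin{satz}[Induction step]\label{step}
There is an absolute constant $K'\ge1$ with the following property. For
every $t_*>0$ there is $t_0$ such that, if $t\ge t_0$ and $\cL^t$ is
screened at scale $\ell$, then $\cL^{t+t_*}$ is screened at some scale
not exceeding $K'\ell$.
\end{satz}
\pf By Theorem \ref{ideal} and Lemma \ref{flux} there are an absolute
$K'$ and an integer $r\le K'\ell/2$ such that
\begin{equation}\label{idealmean}
 \IE\,T^\circ(B_{3r},B_{5r}^c)\le\ep_0^4/2\quad\text{under }\cI^t .
\end{equation}
Let $X=B_{2r}$ and $Y=B_{6r}^c$ be open, and consider the nodes between
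them at time $t+t_*$. In the middle region $V=B_{5r}\setminus B_{3r}$ we
interpolate: a node whose closing time $s$ lies in $(t,t+t_*]$ receives
the law $\cL_s$ with probability $u$, and is ideal otherwise. Let
$\Phi(u)$ be the mean of $T(X,Y)$. Then $\Phi(1)$ is the quantity we want
to bound. By Lemma \ref{basic}(a),(b) and (\ref{idealmean}),
$\Phi(0)\le\ep_0^4/2$.

Differentiate in $u$ and apply Theorem \ref{compare}(b) at each node. As
$t\to\infty$,
\[
 \Phi'(u)\le o(1)\,e^{-t}\sum_{v\in V}
 \IE\big[T(v,X\cup Y)\,\big|\,v\text{ open}\big]
 =o(1)\,e^{t_*}\,\IE\,T(V,X\cup Y).
\]
By Lemma \ref{basic}(b) the last mean is at most
$\IE\,T^\circ(B_{2r},B_{3r}^c)+\IE\,T^\circ(B_{5r},B_{6r}^c)$ under
$\cL^{t+t_*}$. This is bounded by (\ref{annulus}). Thus
$\Phi(1)\le\ep_0^4$ for large $t$, and by Jensen's inequality
$\cL^{t+t_*}$ is screened at scale $2r$. \qed

Choose $t_*$ with $e^{t_*}=2K'^2$, and let $\cL^{t_0}$ be screened at
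scale $\ell_0$. By induction $\cL^{t_0+jt_*}$ is screened at some scale
$\ell_j\le K'^j\ell_0$. The probability that a node of $B_{3\ell_j}$ is
open at that time is at most
$49\ell_j^2e^{-t_0-jt_*}\le49\ell_0^2\,2^{-j}$. If there is no such node,
the transmission through the annulus coincides with the one under $\cL$.
On the exceptional event we use H\"older's inequality and
(\ref{annulus}). Taking $j$ large, we arrive at an absolute scale $L_*$
such that in the standard network
\begin{equation}\label{final}
 \IE\,T^\circ(B_{L_*},B_{3L_*}^c)^{1/4}\le\tfrac32\,\ep_0 .
\end{equation}

\subsection{Eigenfunction correlators}\label{scorr}

We return to $H$. Let $H_N$ be the corresponding operator on the torus
$\IZ^2/2N\IZ^2$, with $N$ large, and let $E>E_*$. The vertex matrices at
energy $E$ are uniformly close to the standard ones if $C_*$ is large.
Comparing a Riemann sum with its integral, we see that the density of
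$z_e$ relative to the uniform law is at most
\[
 1+2\pi\Var\varrho/k_e\le1+CC_*^{-1/2}.
\]
The left side of (\ref{final}) is continuous in the finitely many vertex
matrices involved, by dominated convergence. So for large $C_*$ and
uniform phases, the hypothesis of Theorem \ref{series} holds with
$L=L_*$.

The proof of that theorem carries over to the torus with the true law of
the phases. In each step, first replace the phases of the edges meeting
$B_{3L+1}(v)$ by uniform ones. For large $C_*$ this costs a factor of at
most $2$, which (\ref{iter}) allows. Independence of nodes and isotropy
are used only in this ball, and once the ring is open $\beta$ does not
depend on the replaced phases. Hence, uniformly in $N$ and $E>E_*$,
\begin{equation}\label{decay}
 \IE\,T^\circ(v,w)^{1/4}\le Ce^{-c|v-w|}\qquad(v\neq w).
\end{equation}

\noindent\textbf{Proof of Theorem \ref{main2}: } We adapt the spectral
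averaging argument of \cite{Aiz}. Constants may now depend on $I$,
$\varrho$ and $\sup|q_e|$, except in exponents. For $E\in I$ the
$L_2$-norm of a solution on an edge is comparable to the norm of its two
amplitudes.

Let $|v-w|\ge2$ and let $\psi$ be an eigenfunction of $H_N$ with
eigenvalue $E\in I$. Outside $v$ it is a scattering solution generated by
the amplitudes that $v$ emits. Its $24$ amplitudes on the edges of $w$
form a vector $a$ with
\[
 (1-\operatorname{diag}(z)K_0)\,a=a',\qquad
 \|a'\|\le CT^\circ(v,w)^{1/2}\|\chi_v\psi\| .
\]
Here $z$ lists the phases of these edges. The contraction $K_0$ consists
of the vertex matrices of $w$ and the block $S_{ww}$ of the state in which
$v$ and $w$ are open. By Cramer's rule,
\[
 \|\chi_w\psi\|\le F(E)\|\chi_v\psi\|,\qquad
 F(E)=\frac{C\,T^\circ(v,w)^{1/2}}{|\det(1-\operatorname{diag}(z)K_0)|}.
\]
This holds except at the countably many energies at which the graph with
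$v$, or $v$ and $w$, open has a bound state. Neither these energies nor
$F$ depend on the lengths of the edges of $v$. The determinant has
constant term $1$ and degree at most two in each of twelve phases, on
which $T^\circ(v,w)$ and $K_0$ do not depend. Thus (\ref{affine}), the
Schwarz inequality and (\ref{decay}) give
$\IE F(E)^{1/4}\le Ce^{-c|v-w|}$.

Let $e$ be an edge of $v$ and vary $l_e$. The eigenvalues $E_n$ and
orthonormal eigenfunctions $\psi_n$ can be labelled analytically, and
Hadamard's formula \cite[Section 3.1]{BK} reads
\[
 \partial E_n/\partial l_e=-\big(|\psi_n'|^2+(E_n-q_e)|\psi_n|^2\big)\big|_e ,
\]
the right side being constant along $e$. So
$\|\psi_n\|_{L_2(e)}^2\le C|\partial E_n/\partial l_e|$ for $E_n\in I$.
Except for countably many $E$, the condition that $E$ be an eigenvalue is
a $2\times2$ eigenvalue problem for $z_e$. It therefore holds for at most
$C$ values of $l_e$ in the support of $\varrho$, counted with
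multiplicity. Change variables from $l_e$ to $E_n$, which also shows that
the exceptional energies do not contribute. Summing over the edges of
$v$, we get
\[
 \IE\sum_{E_n\in I}\|\chi_v\psi_n\|^{7/4}\|\chi_w\psi_n\|^{1/4}
 \le C\int_I\IE F(E)^{1/4}\,dE\le Ce^{-c|v-w|}.
\]
The same bound holds with $v$ and $w$ interchanged. With $F$ replaced by
$1$ the argument bounds $\IE\sum_{E_n\in I}\|\chi_v\psi_n\|^2$, which
takes care of $|v-w|\le1$. By the Schwarz inequality,
\[
 \IE\sum_{E_n\in I}\|\chi_v\psi_n\|\,\|\chi_w\psi_n\|\le C_Ie^{-c|v-w|}.
\]
This sum dominates $\|\chi_v\varphi(H_N)P_I(H_N)\chi_w\|$ for
$|\varphi|\le1$. As $N\to\infty$, $H_N$ converges to $H$ in the strong
resolvent sense. The supremum in the theorem may be restricted to
continuous $\varphi$ with compact support in $I$. Fatou's lemma finishes
the proof, with $\gamma=c/2$. \qed

\noindent\textbf{Proof of Theorem \ref{main1}: } By Theorem \ref{main2},
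almost surely
\[
 \sum_we^{\gamma|w|}\sup_{|\varphi|\le1}
 \|\chi_w\varphi(H)P_I(H)\chi_v\|<\infty
\]
for all $v$ and all $I$ in a countable cover of $(E_*,\infty)$. Take
$\varphi(E)=e^{-itE}$. The operators $\chi_wP_I(H)$ are compact, so the
RAGE theorem shows that the range of $P_I(H)\chi_v$ lies in the pure
point subspace. Next take for $\varphi$ the characteristic function of an
eigenvalue $E$. Then the vectors $P_{\{E\}}(H)\chi_vf$ decay at the rate
$\gamma$. They span a dense subspace of the eigenspace, and
orthonormalizing a countable spanning family gives the required basis.
\qed

\begin{thebibliography}{99}
\bibitem{AALR} E.~Abrahams, P.~W.~Anderson, D.~C.~Licciardello,
T.~V.~Ramakrishnan, Scaling theory of localization: absence of quantum
diffusion in two dimensions, Phys. Rev. Lett. 42 (1979), 673--676.
\bibitem{Aiz} M.~Aizenman, Localization at weak disorder: some elementary
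bounds, Rev. Math. Phys. 6 (1994), 1163--1182.
\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~Schenker, G.~Stolz,
Moment analysis for localization in random Schr\"odinger operators,
Invent. Math. 163 (2006), 343--413.
\bibitem{AM} M.~Aizenman, S.~Molchanov, Localization at large disorder
and at extreme energies: an elementary derivation, Commun. Math. Phys.
157 (1993), 245--278.
\bibitem{ASFH} M.~Aizenman, J.~Schenker, R.~Friedrich, D.~Hundertmark,
Finite-volume fractional-moment criteria for Anderson localization,
Commun. Math. Phys. 224 (2001), 219--253.
\bibitem{AS} S.~Armstrong, C.~Smart, Quantitative stochastic
homogenization of convex integral functionals, Ann. Sci. \'Ec. Norm.
Sup\'er. 49 (2016), 423--481.
\bibitem{BK} G.~Berkolaiko, P.~Kuchment, \emph{Introduction to Quantum
Graphs}, Amer. Math. Soc., Providence, 2013.
\bibitem{EHS} P.~Exner, M.~Helm, P.~Stollmann, Localization on a quantum
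graph with a random potential on the edges, Rev. Math. Phys. 19 (2007),
923--939.
\bibitem{FS} J.~Fr\"ohlich, T.~Spencer, Absence of diffusion in the
Anderson tight binding model for large disorder or low energy, Commun.
Math. Phys. 88 (1983), 151--184.
\bibitem{KP1} F.~Klopp, K.~Pankrashkin, Localization on quantum graphs
with random vertex couplings, arXiv:0710.3065.
\bibitem{KP2} F.~Klopp, K.~Pankrashkin, Localization on quantum graphs
with random edge lengths, arXiv:0810.1006.
\bibitem{KS} T.~Kottos, U.~Smilansky, Periodic orbit theory and spectral
statistics for quantum graphs, Ann. Phys. 274 (1999), 76--124.
\bibitem{LPPV} D.~Lenz, N.~Peyerimhoff, O.~Post, I.~Veseli\'c, Continuity
of the integrated density of states on random length metric graphs,
arXiv:0811.4513.
\bibitem{Min} N.~Minami, Local fluctuation of the spectrum of a
multidimensional Anderson tight binding model, Commun. Math. Phys. 177
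(1996), 709--725.
\bibitem{OAI} OpenAI, Pure-point spectrum for the two-dimensional
Anderson model at every positive disorder, preprint, September 2026,
\texttt{github.com/openai/math}.
\bibitem{Sab} M.~Sabri, Anderson localization for a multi-particle
quantum graph, arXiv:1201.6247.
\bibitem{Sch} C.~Schubert, Localization for quantum graphs with a random
potential, arXiv:1208.6278.
\end{thebibliography}
\end{document}
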